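# Rank-one symmetric spaces are not optimally quarter-pinched

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complex, quaternionic or octonionic hyperbolic space carries a Riemannian metric that is bi-Lipschitz to the symmetric metric and has strictly quarter-pinched negative curvature. This answers a question of Gromov and disproves the optimal pinching conjecture in every case. For complex and quaternionic hyperbolic $m$-space, the optimal pinching tends to $1$ at the rate $1/m$. The proof develops an invertible version of the Wenger–Young iteration.

## 1. Introduction

Let $X=\mathbb KH^m$, where $\mathbb K\in\{\mathbb C,\mathbb H,\mathbb O\}$, $m\ge2$, and $m=2$ if $\mathbb K=\mathbb O$. Put $r=\dim_{\mathbb R}\mathbb K-1$. The symmetric metric satisfies $-1\le\sec\le-\frac14$. Gromov [G93] asked whether an equivalent metric can be better pinched.

Let $\kappa(X)$ be the supremum of those $\kappa$ for which $X$ is quasi-isometric to a complete simply connected manifold with $-1\le\sec\le-\kappa$. The conjecture, as recorded by Pansu [P16, §1.2], is that $\kappa(X)=\frac14$.

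**Previous results.** To my knowledge, no lower bound better than $\frac14$ was known for any such $X$. The known results are obstructions.

* Pansu [P08] determined the optimal pinching of certain groups $\mathbb R\ltimes\mathbb R^n$, where homogeneous metrics cannot be improved.
* For $X$ itself, he proved [P16, Theorem 1 and §1.2]
$$\sqrt{\kappa(X)}\le\frac{\dim X-2}{\dim X-2+r}.\tag{1}$$
* Strict quarter-pinching is impossible on closed complex hyperbolic manifolds [H, YZ], and on complete manifolds with nonabelian nilpotent fundamental group [BK].

The preprint [P11] announced that $\kappa(\mathbb CH^2)=\frac14$. Its author later called that approach nonconclusive and listed the problem as open [P16, §1.2]. Part (i) below shows that the announced statement is false.

**Theorem A.** *In each of the following cases, $X$ has a smooth complete metric, bi-Lipschitz to the symmetric metric, with $-1\le\sec\le-\kappa$.*

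1. *(i) $X=\mathbb CH^2$, for some $\kappa>\frac14$.*
2. *(ii) $X\ne\mathbb CH^2$, for every positive $\kappa<\left(\frac{r+1}{2r+1}\right)^2$. This bound is $\frac49,\frac{16}{49},\frac{64}{225}$ for $\mathbb K=\mathbb C,\mathbb H,\mathbb O$ respectively.*
3. *(iii) $\mathbb K\in\{\mathbb C,\mathbb H\}$ and $m>2r(4r+1)k$ with $k\ge1$ an integer, for every positive $\kappa<\left(\frac{k+1}{k+2}\right)^2$.*

Thus $\kappa(X)>\frac14$ in every case. We do not determine its exact value, but (iii) and (1) show that $1-\kappa(\mathbb KH^m)$ has exact order $1/m$. For example,
$$1-\frac{10}{m+10}\le\sqrt{\kappa(\mathbb CH^m)}\le1-\frac1{2m-1}.$$

The proof has a second consequence. Let $N$ be the nilpotent Iwasawa group of $X$, with its Carnot metric $d_c$.

**Theorem B.** *For $\kappa$ as in Theorem A, there is a locally $\sqrt\kappa$-Hölder homeomorphism $\mathbb R^{\dim N}\to(N,d_c)$.*

In particular, every Heisenberg group, including the three-dimensional one, admits such a homeomorphism with exponent greater than $\frac12$. This disproves Gromov's Hölder equivalence conjecture (see [G96] and [P16, §1.1]). Previously, Wenger and Young [WY] had constructed non-injective maps onto the first Heisenberg group with exponents approaching $\frac23$. Schikorra [S] had constructed embeddings of $(n+1)$-balls in the $n$-th Heisenberg group with exponent greater than $\frac12$, for $n\ge3$.

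**Method.** Wenger and Young iterate a bounded, lattice-equivariant correction of a large dilation $\delta_\lambda$. The correction makes edges horizontal, so that they are stretched by $\lambda$ rather than $\lambda^2$. Regions with uncontrolled constants are collapsed, and constants independent of $\lambda$ disappear from the exponents.

We carry this out with diffeomorphisms, making whole fibrations horizontal (§4, §5). For $\mathbb CH^2$ some exceptional tubes remain, and we nearly collapse them (§6). The result is an expanding map whose logarithmic expansion rates have ratio less than $2$. In §3 we turn any such map into a pinched metric.

## 2. Notation

Let $V=\mathbb K^{m-1}$, and let $\mathfrak z=\operatorname{Im}\mathbb K$ have standard basis $e_1,\dots,e_r$. Put $\omega(v,v')=\operatorname{Im}\sum_i\bar v_iv_i'$. Then $N=V\oplus\mathfrak z$, with
$$(v,z)(v',z')=(v+v',\,z+z'+\omega(v,v')),\qquad\delta_\lambda(v,z)=(\lambda v,\lambda^2z).$$
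The left-invariant forms $dv$ and $\theta=dz-\omega(v,dv)=\sum_j\theta_je_j$ identify each tangent space with $V\oplus\mathfrak z$. They define a left-invariant metric $g$, with distance $d_R$. All differentials are written in this frame. If $\Pi$ is the projection onto $\mathfrak z$, then
$$D\delta_\lambda=\lambda\,(I+(\lambda-1)\Pi).$$

For any $\Lambda>1$, the space $X$ is bi-Lipschitz diffeomorphic to
$$(\mathbb R\times N,\ dt^2+\delta_{\Lambda^t}^*g),\tag{2}$$
because both are left-invariant metrics on the solvable Iwasawa group.

Let $\Gamma$ be the lattice of points with integer coordinates. The compact manifold $M=\Gamma\backslash N$ is a principal torus bundle $\mathrm{pr}:M\to\mathbb T=V/V_{\mathbb Z}$. Let $Z_j$ be the vertical field corresponding to $e_j$. Its orbits are circles of period $1$.

Let $\mathcal D$ be the group of diffeomorphisms of $N$ that are smoothly isotopic to the identity through diffeomorphisms commuting with $\Gamma$. We use the same letter for an element of $\mathcal D$ and the induced map of $M$. We will use three elementary facts.

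* Isotopies of $M$ starting at the identity lift to $\mathcal D$.
* For integers $\lambda\ge1$, we have $\delta_\lambda^{-1}\mathcal D\delta_\lambda\subset\mathcal D$.
* A local diffeomorphism of $N$ commuting with $\Gamma$ is a diffeomorphism, since it lifts a covering of $M$.

For smooth $\gamma:N\to V$ and $h:N\to\mathfrak z$, let $R=R(\gamma,h)$ be the map $x\mapsto x\cdot(\gamma(x),h(x))$. Direct calculation gives
$$R^*dv=dv+d\gamma,\qquad R^*\theta=\theta+dh+2\omega(dv,\gamma)-\omega(\gamma,d\gamma).\tag{3}$$
Suppose that $\gamma,h$ are functions on $M$. The path $R(t\gamma,th)$ shows that $R\in\mathcal D$ in two cases.

* **Small maps:** $\gamma$ and $h$ are sufficiently $C^1$-small.
* **Shears:** $\gamma$ and $h$ depend only on a set $s$ of real coordinates of $v$, and $s(\gamma)=0$. The inverse is $R(-\gamma,-h)$.

A *$j$-function* is a smooth function $f$ on $M$ with $Z_lf=0$ for all $l\ne j$. When $j$ is fixed, write $\dot f=Z_jf$, and write $\oint f$ for the average over $Z_j$-circles. If $\oint f=0$, then $\int_0^1t\,f(x\cdot(0,te_j))\,dt$ is a $j$-function with derivative $f$. We call it *the primitive* of $f$. This operation is bounded in $C^1$.

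For complex numbers, put $(x+iy)\wedge(x'+iy')=xy'-yx'$.

**Lemma 1.** *For each $j$ there are complex-valued $j$-functions $\gamma_j,f_j$ such that $\oint\gamma_j\wedge\dot\gamma_j=1$ and $\dot f_j$ vanishes nowhere. In particular, $\operatorname{Re}\gamma_j$ is nonconstant on every $Z_j$-circle.*

*Proof.* Choose smooth real functions $\chi_1,\dots,\chi_J$ on $\mathbb T$, supported in trivializing open sets, with $\sum\chi_\nu^2=1$. Let $t_\nu$ be the $j$-th fibre coordinate in the $\nu$-th trivialization. By orthogonality, we may take
$$\gamma_j=\sum_\nu(2\pi\nu)^{-1/2}\chi_\nu e^{2\pi i\nu t_\nu}.$$

For large $L$, the function $u=\exp(iL\operatorname{Re}\gamma_j)$ maps every $Z_j$-circle onto the unit circle. For each $Z_j$-circle, the function $\xi\mapsto\oint e^{\langle\xi,u\rangle}$ on $\mathbb R^2$ is therefore proper, with positive definite Hessian. Its minimizer $\xi$ depends smoothly on the circle and satisfies $\oint e^{\langle\xi,u\rangle}u=0$. Let $f_j$ be the primitive of $e^{\langle\xi,u\rangle}u$. ∎

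## 3. From expanding maps to pinched metrics

For $0<a\le b$, an *$(a,b)$-map* is a map $F=\delta_\Lambda\circ\Phi$, with $\Lambda\ge2$ an integer and $\Phi\in\mathcal D$, such that
$$e^a|\xi|\le|DF\,\xi|\le e^b|\xi|\qquad\text{for all }\xi\in TN.$$
For a dilation, the best ratio is $a/b=\frac12$.

**Proposition 2.** *If an $(a,b)$-map exists, then the conclusions of Theorems A and B hold for every positive $\kappa<(a/b)^2$.*

*Proof.* We interpolate the metrics $(F^k)^*g$, $k\in\mathbb Z$. Curvature involves second derivatives, so we must first straighten this sequence. The use of the nonpositively curved space of inner products to adapt a metric to a map is inspired by [BN, Bo].

**Step 1: straightening.** We use these standard facts ([Bh, Chapters 4 and 6], [BH, Part II]). The inner products on a real vector space, with the metric $\operatorname{tr}((q^{-1}dq)^2)$, form a CAT(0) manifold. Its geodesics are $t\mapsto q(e^{2tS}\cdot,\cdot)$, with $S$ self-adjoint for $q$. The midpoint $q\#q'$ is the matrix geometric mean. It is smooth, natural under linear isomorphisms, and monotone in both arguments. Moreover,
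$$\operatorname{dist}(o,q\#q')^2\le\tfrac12\operatorname{dist}(o,q)^2+\tfrac12\operatorname{dist}(o,q')^2-\tfrac14\operatorname{dist}(q,q')^2,\tag{4}$$
$$\operatorname{dist}(o\#o',q\#q')^2\le\tfrac12\operatorname{dist}(o,q)^2+\tfrac12\operatorname{dist}(o',q')^2.\tag{5}$$

Define smooth metrics on $N$ by $q^0_k=(F^k)^*g$ and $q^{j+1}_k=q^j_k\#q^j_{k+1}$. By induction, $q^j_k$ is $\Gamma$-invariant for $k\ge0$, and
$$q^j_{k+1}=F^*q^j_k,\qquad e^{2a}q^j_k\le q^j_{k+1}\le e^{2b}q^j_k.\tag{6}$$
At a fixed point of $N$, put
$$\ell^j_k=\operatorname{dist}(q^j_k,q^j_{k+1})^2,\qquad\eta^j_k=\operatorname{dist}(q^j_{k+1},q^{j+2}_k)^2.$$
Let $(Au)_k=\frac12(u_k+u_{k+1})$. Inequalities (4) and (5) give, respectively,
$$\ell^{j+1}+4\eta^j\le A\ell^j,\qquad\eta^{j+1}\le A\eta^j.$$
Hence $Q^j=\ell^j+4j\eta^{j-1}$ satisfies $Q^1\le A\ell^0$ and $Q^{j+1}\le AQ^j$. Since $\ell^0\le4b^2\dim N$, we obtain
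$$\eta^{j-1}\le b^2\dim N/j\tag{7}$$
uniformly in $k$ and in the point.

Write $q_k=q_k^j$, and define $q_k$-self-adjoint operators $S_k^\pm$ by
$$q_{k\pm1}=q_k(e^{\pm2S_k^\pm}\cdot,\cdot).$$
By (6), their spectra lie in $[a,b]$. In a $q_k$-orthonormal basis,
$$\eta^j_{k-1}=\operatorname{dist}\big(I,\ e^{-S_k^-}\#e^{S_k^+}\big)^2.$$
The right side is continuous on the compact set of pairs of symmetric matrices with spectra in $[a,b]$. It vanishes only when the two matrices are equal. So (7) implies that $\|S^+_k-S^-_k\|\to0$ uniformly as $j\to\infty$.

**Step 2: interpolation.** Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,-\frac14]$ and $1$ on $[\frac14,\infty)$. For $|\tau|<\frac34$, set
$$g_{k+\tau}=q_k\Big(\exp\big(2\tau[\chi(\tau)S_k^++(1-\chi(\tau))S_k^-]\big)\cdot,\cdot\Big).$$
On overlaps, both definitions give the geodesic from $q_k$ to $q_{k+1}$. Thus $g_t$ is a smooth family, $g_{t+1}=F^*g_t$, and $g_t$ is $\Gamma$-invariant for $t>\frac14$.

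Put $S=\frac12g_t^{-1}\partial_tg_t$, which is $g_t$-self-adjoint. At a point where $S_k^+=S_k^-$, we have $S=S_k^+$ for all $|t-k|<\frac34$. Given $0<\varepsilon<a$, compactness of the set of pairs therefore lets us fix $j$ so large that
$$\operatorname{spec}S\subset[a-\varepsilon,b+\varepsilon],\qquad\|\partial_tS\|_{g_t}\le\varepsilon\tag{8}$$
everywhere.

**Step 3: curvature.** Let $G=dt^2+\rho^2g_t$ on $\mathbb R\times N$, with $\rho$ a large constant. The slices have shape operator $S$, independently of $\rho$.

The curvature of $g_t$ and the tensor $\nabla^{g_t}S$ are uniformly bounded with respect to $g_t$. Indeed, powers of $F$ reduce this claim to $t\in[1,2]$, where everything descends to the compact manifold $[1,2]\times M$. Measured in $G$, the intrinsic curvature of the slices is thus $O(\rho^{-2})$, and the Codazzi terms are $O(\rho^{-1})$.

Every tangent plane has an orthonormal basis $u,\ \cos\vartheta\,\partial_t+\sin\vartheta\,w$, where $u,w$ are orthonormal and tangent to a slice. The Riccati, Gauss and Codazzi equations give
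$$-\sec=\cos^2\vartheta\,\langle(S^2+\partial_tS)u,u\rangle+\sin^2\vartheta\,\big(\langle Su,u\rangle\langle Sw,w\rangle-\langle Su,w\rangle^2\big)+O(\rho^{-1}).$$
By (8), for large $\rho$,
$$(a-\varepsilon)^2-2\varepsilon\le-\sec\le(b+\varepsilon)^2+2\varepsilon.$$
For small $\varepsilon$, a constant multiple of $G$ has the required curvature.

**Step 4: bi-Lipschitz equivalence.** Let $\Phi_\tau$, $0\le\tau\le1$, be an equivariant isotopy that equals the identity near $0$ and $\Phi$ near $1$. Define
$$\Psi(k+\tau,x)=\big(k+\tau,\ \delta_\Lambda^{-k}\Phi_\tau F^k(x)\big).$$
The definitions agree near integer times, so $\Psi$ is a diffeomorphism.

It conjugates the isometry $(t,x)\mapsto(t-1,Fx)$ of $G$ to the isometry $(t,x)\mapsto(t-1,\delta_\Lambda x)$ of (2). On $[1,2]\times N$ it commutes with $\Gamma$, which acts there cocompactly and preserves both metrics. Hence $D\Psi$ and its inverse are uniformly bounded. So $G$ is bi-Lipschitz to (2), and in particular complete.

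**Step 5: the Hölder homeomorphism.** As in [WY], and in Shub's conjugacy theorem [Sh], put $P=\lim_k\delta_\Lambda^{-k}F^k$. Since $\Phi$ has bounded displacement, consecutive terms are at $d_c$-distance $O(\Lambda^{-k})$. Thus $P$ is continuous, has bounded displacement, and satisfies $PF=\delta_\Lambda P$.

We have $d_R\le d_c\le C(d_R+1)$ by [WY, Lemma 2.1]. Therefore, for all $k\ge0$,
$$e^{ak}d_R(x,y)-C\le\Lambda^kd_c(Px,Py)\le C\big(e^{bk}d_R(x,y)+1\big).$$
The left inequality shows that $P$ is injective and that $\log\Lambda\ge a$. Since $P$ is also proper, invariance of domain makes it a homeomorphism. For $0<d_R(x,y)\le1$, choose $k$ with $e^{-b(k+1)}<d_R(x,y)\le e^{-bk}$. The right inequality then gives $d_c(Px,Py)\le C'd_R(x,y)^{a/b}$. ∎

It remains to construct $(a,b)$-maps with the appropriate ratios.

## 4. Making a circle fibration horizontal: case (ii)

**Lemma 3.** *Suppose $X\ne\mathbb CH^2$. For each $j$ there is $\phi_j\in\mathcal D$ with*
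$$\phi_j^*\theta(Z_j)=0,\qquad\phi_j^*\theta(Z_l)=e_l\quad(l\ne j).$$

*Proof.* Let $W\subset V$ be spanned by $(1,0,\dots,0)$ and $(e_j,0,\dots,0)$. Identify $W$ with $\mathbb C$, so that $\omega(w,w')=(w\wedge w')e_j$ on $W$. Since $\dim_{\mathbb R}V>2$, there is a standard real basis vector $v_0\notin W$. Let $s:M\to\mathbb R/\mathbb Z$ be its coordinate. We will compose a small map with a large shear.

*The shear.* The curve
$$c(s)=e^{2\pi is}+\tfrac12e^{-8\pi is}\in W$$
never vanishes, and $\int_0^1c=0$ and $\int_0^1c\wedge c'=0$. For every $L>0$ there is therefore a periodic function $\beta$ with $\beta'=L^2\omega(c,c')-2L\omega(v_0,c)$. By (3), the shear $\sigma=R(Lc(s),\beta(s))$ satisfies
$$\sigma^*\theta=\theta+2L\,\omega(dv-v_0\,ds,\ c(s)).\tag{9}$$

*An auxiliary function.* Let $f$ be a sufficiently small nonzero multiple of $\operatorname{Re}\gamma_j$, and put $u=c(s+f)$. We claim that there is a $j$-function $w:M\to W$ with
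$$u\wedge\dot w=\tfrac12,\qquad\oint f\dot w=0.\tag{10}$$

The four real components of $y=(u,fu)$ are linearly independent on each $Z_j$-circle. Indeed, $s$ is constant on the circle and $f$ is not. A linear relation would thus give
$$\langle\xi+t\xi',c(s+t)\rangle=0$$
for $t$ in an interval, and then for all $t$ by analyticity. Comparing $t$ with $t+1$ gives $\langle\xi',c\rangle\equiv0$, and hence also $\langle\xi,c\rangle\equiv0$. Since $c$ spans $W$, both vectors vanish.

The Gram matrix $\oint y\otimes y$ is therefore invertible. Put
$$w_0=\frac{iu}{2|u|^2},\qquad\zeta=-\Big(\oint y\otimes y\Big)^{-1}\oint(w_0,fw_0),\qquad w_1=w_0+\langle\zeta,y\rangle u.$$
Then $u\wedge w_1=\frac12$ and $\oint w_1=\oint fw_1=0$. The primitive $w$ of $w_1$ satisfies (10).

*The small map.* Let $A=\oint w\wedge\dot w$. For large $L$, define
$$\rho=\frac2{1+\sqrt{1+4A/L^2}},\qquad\gamma=fv_0+\frac\rho Lw.$$
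Then $\dot\rho=0$ and $\rho^2A/L^2=1-\rho$. By (10) and integration by parts, $\oint f\dot w=\oint\dot fw=0$. Consequently
$$\oint\omega(\gamma,\dot\gamma)=(1-\rho)e_j.$$
Let $h$ be the primitive of $\omega(\gamma,\dot\gamma)-(1-\rho)e_j$. As $L\to\infty$, we have $(\gamma,h)\to(fv_0,0)$ in $C^1$. Fix $L$ so large that $\psi=R(\gamma,h)$ is a small map.

Put $\phi_j=\sigma\psi$. By (3), (9) and (10),
$$\phi_j^*\theta(Z_j)=e_j+\dot h-\omega(\gamma,\dot\gamma)+2\rho\,\omega(\dot w,u)=e_j-(1-\rho)e_j-\rho e_j=0.$$
All functions used are $j$-functions, which gives the assertion for $l\ne j$. ∎

**Proof of case (ii).** For a large integer $\lambda$, put
$$F=\delta_\lambda\phi_r\delta_\lambda\cdots\delta_\lambda\phi_1\delta_\lambda.$$
The map $\delta_\lambda^{-r-1}F$ is a composition of the maps $\delta_\lambda^{-j}\phi_j\delta_\lambda^j$, so it lies in $\mathcal D$.

By Lemma 3, at every point $\Pi D\phi_j\Pi$ is the orthogonal projection onto $\operatorname{span}\{e_l:l\ne j\}$. The product of these $r$ projections is zero. Since $D\delta_\lambda=\lambda^2(\Pi+O(\lambda^{-1}))$, the term of order $\lambda^{2r+2}$ in $DF$ vanishes. Each dilation also expands by at least $\lambda$. Hence
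$$C^{-1}\lambda^{r+1}|\xi|\le|DF\,\xi|\le C\lambda^{2r+1}|\xi|,$$
with $C$ independent of $\lambda$. As $\lambda\to\infty$, we get $a/b\to\frac{r+1}{2r+1}$. Apply Proposition 2. ∎

## 5. Keeping vectors horizontal: case (iii)

We now arrange that a vector, once made horizontal, stays horizontal through $k$ steps.

Put $p=2rk$ and $q=2rp$. The hypothesis says that $m-1\ge p+2q$, so we may work in a coordinate subspace $\mathbb K^p\oplus\mathbb K^{2q}\subset V$. Let $s:V\to\mathbb R^p$ record the real parts of the first $p$ coordinates. For $l\le p$, regard $\mathbb R^l\subset\mathbb R^p\subset\mathbb K^p$ in the standard way. Scalars act on the right. Unitary matrices over $\mathbb K$ preserve $\omega$.

A *$j$-frame* consists of a real linear map $E:\mathbb R^{rj}\to V$ and a unitary $2q\times2q$ matrix $U$ over $\mathbb K$ such that
$$s\circ E\text{ is injective},\qquad\operatorname{im}E\subset\mathbb R^{2rj}\oplus U(\mathbb K^q\oplus0).$$
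A *smooth family in $\mathcal D$* is understood to include isotopies to the identity that depend smoothly on the parameter.

**Lemma 4.** *Let $0\le j<k$, and let $(E_y,U_y)$ be a smooth family of $j$-frames over a compact manifold $Y$. There are a smooth family $\phi_y\in\mathcal D$ and a smooth family of $(j+1)$-frames $(E'_{y,x},U'_{y,x})$ over $Y\times M$ such that*
$$D\phi_y(x)\big(\operatorname{im}E_y\oplus\mathfrak z\big)=\operatorname{im}E'_{y,x}\subset V.$$

*Proof.* We suppress $y$. All choices will be smooth in $y$, and all constants are uniform by compactness. Put $\mathcal F=\operatorname{im}E\oplus\mathfrak z$.

Using Lemma 1, let $f=\varepsilon(f_1,\dots,f_r):M\to\mathbb R^{2r}$, with $\varepsilon>0$ small. Place it in coordinates $2rj+1,\dots,2r(j+1)$ of $\mathbb R^p$. Both $s\circ E$ and $df|_{\mathfrak z}$ are injective, and $s\circ E$ and $f$ use disjoint coordinates. So $d(s+f)$ is injective on $\mathcal F$.

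Let
$$c(s)=(\cos2\pi s_i,\ \sin2\pi s_i)_{i\le p}\in\mathbb R^{2p},\qquad u=c(s+f).$$
Then $du|_{\mathcal F}$ is injective, with image orthogonal to $u$. For $1\le l\le r$, there is a unique $w_l(x)\in du_x(\mathcal F)$ such that $w_l\cdot du=-\frac12\theta_l$ on $\mathcal F$. It depends smoothly on $x$. Differentiating $w_l\cdot u=0$, a device going back to Nash [N], gives
$$u\cdot dw_l=\tfrac12\theta_l\quad\text{on }\mathcal F.\tag{11}$$

In $\mathbb K^q=(\mathbb K^{2p})^r$, put $\mathbf c=(c,\dots,c)$ and $w=(w_1e_1,\dots,w_re_r)$. Then $\omega(\mathbf c,d\mathbf c)=\omega(w,dw)=0$. Let $\iota(\eta)=U(0,\eta)$, and define
$$\psi=R(f+L^{-1}\iota w,\,0),\qquad\sigma=R(L\iota\mathbf c(s),\,0),\qquad\phi=\sigma\psi.$$
The map $\sigma$ is a shear, and $\psi$ is small for large $L$.

The space $dv(\mathcal F)=\operatorname{im}E$ is $\omega$-orthogonal to both $\mathbb R^p$ and $\operatorname{im}\iota$. Thus (3) and (11) give, on $\mathcal F$,
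$$\phi^*\theta=\theta+2\omega(dw,\mathbf c(s+f))=\theta-2\sum_l(u\cdot dw_l)e_l=0.$$
So $E'=D\phi\circ(E\oplus\mathrm{id}_{\mathfrak z})$ takes values in $V$. It is given on $\mathcal F$ by
$$dv+df+\iota\big(L(du,\dots,du)+L^{-1}dw\big).$$
Its $\mathbb K^p$-component is $d(s+f)$, which is injective and takes values in $\mathbb R^{2r(j+1)}$.

Write its $\mathbb K^{2q}$-component as $\xi\mapsto U(H_1\xi,H_2\xi)$, where $H_1,H_2$ are $q\times r(j+1)$ matrices over $\mathbb K$. As $L\to\infty$, the matrix $H_2/L$ converges uniformly to an injective real matrix. Fix $L$ so large that $H_2^*H_2$ is everywhere invertible. Then $T=H_1(H_2^*H_2)^{-1}H_2^*$ satisfies $TH_2=H_1$.

Obtain $U'$ by applying Gram–Schmidt to the columns of the invertible matrix
$$U\begin{pmatrix}T&I\\I&0\end{pmatrix}.$$
The span of its first $q$ columns contains every $U(H_1\xi,H_2\xi)$. Hence $(E',U')$ is a $(j+1)$-frame. ∎

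**Proof of case (iii).** Start with the $0$-frame $(0,I)$ over a point, and apply Lemma 4 $k$ times. We obtain smooth families $\phi_j(\,\cdot\,;x_1,\dots,x_{j-1})$ in $\mathcal D$, with parameters in $M^{j-1}$. Let $A_j$ be the differential of this map at $x_j$, with the parameters held fixed. For every $(x_1,\dots,x_k)\in M^k$,
$$\Pi A_jA_{j-1}\cdots A_i\Pi=0\qquad(1\le i\le j\le k).\tag{12}$$

For a large integer $\lambda$ and $x\in N$, define
$$x_1=\delta_\lambda x,\qquad x_{j+1}=\delta_\lambda\phi_j(x_j;x_1,\dots,x_{j-1}),\qquad F(x)=x_{k+1},$$
where the parameters are taken modulo $\Gamma$. Replacing $x$ by $\nu x$, with $\nu\in\Gamma$, replaces $x_j$ by $\delta_\lambda^j(\nu)x_j$. So $\Phi=\delta_\lambda^{-k-1}F$ commutes with $\Gamma$.

Let $\xi_j$ be the derivative of $x_j$ in a direction $\xi$. With constants independent of $\lambda$,
$$\xi_{j+1}=D\delta_\lambda\big(A_j\xi_j+O(|\xi_1|+\dots+|\xi_{j-1}|)\big).$$
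For large $\lambda$, induction gives $|\xi_{j+1}|\ge C^{-1}\lambda|\xi_j|$. Thus $|DF\,\xi|\ge C^{-k}\lambda^{k+1}|\xi|$. This argument does not use (12), so it applies uniformly along the isotopies of the $\phi_j$. These give a path of equivariant local diffeomorphisms from the identity to $\Phi$. Hence $\Phi\in\mathcal D$.

The same estimates show that each $\xi\mapsto\xi_j$ is invertible, and that
$$DF=D\delta_\lambda\,\tilde A_k\,D\delta_\lambda\cdots\tilde A_1\,D\delta_\lambda,\qquad\tilde A_j=A_j+O(\lambda^{-1}).$$
Substitute $D\delta_\lambda=\lambda(I+(\lambda-1)\Pi)$ and expand. A term with $n\ge1$ factors $\Pi$ has coefficient at most $\lambda^{k+1+n}$. By (12), each of its $n-1$ blocks $\Pi\tilde A_j\cdots\tilde A_i\Pi$ is $O(\lambda^{-1})$. Since $\Pi^2=\Pi$, the term is $O(\lambda^{k+2})$. The term without $\Pi$ is $O(\lambda^{k+1})$.

Therefore $\|DF\|=O(\lambda^{k+2})$, and we obtain $a/b\to\frac{k+1}{k+2}$ as $\lambda\to\infty$. Apply Proposition 2. ∎

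## 6. The complex hyperbolic plane: case (i)

Here $v=x+iy\in\mathbb C$, we identify $\mathfrak z$ with $\mathbb R$, and $Z=Z_1$. Thus $\theta=dz-x\,dy+y\,dx$ and $d\theta=-2\,dx\wedge dy$.

**Lemma 5.** *There is $C_0>0$ such that, for every $\beta>0$, some $\phi\in\mathcal D$ satisfies*
$$|\phi^*\theta(Z)|\le\beta,\qquad\|D(\mathrm{pr}\circ\phi^{-1})\|\le C_0.$$

The essential point is that $C_0$ does not depend on $\beta$.

*Proof.* **Step 1: horizontal fibres outside finitely many tubes.** The function $f_0=e^{-2\pi iz-\pi|v|^2}$ satisfies $df_0=-2\pi if_0(\theta-i\bar v\,dv)$. Summing its left translates by $(\nu,0)$, $\nu\in\mathbb Z[i]$, gives the $\Gamma$-invariant theta function
$$f=e^{-2\pi iz-\pi|v|^2}\sum_{\nu\in\mathbb Z[i]}e^{-\pi|\nu|^2-2\pi\bar\nu v}.$$
It satisfies $df\wedge dv=-2\pi if\,\theta\wedge dv$. The sum is holomorphic in $v$ and positive at $0$. Hence $f$ vanishes only over a finite set $\Sigma\subset\mathbb T$.

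Let $\eta=\operatorname{Re}(f\,dv)$. Then $\eta(Z)=0$ and $d\eta=2\pi\,\theta\wedge\operatorname{Re}(-if\,dv)$. It follows that
$$\eta\wedge d\eta=\pi|f|^2\,\theta\wedge d\theta,\qquad\theta\wedge d\eta=\eta\wedge d\theta=0.$$
For a function $\tau$ on $\mathbb T$ and a constant $t$, the form $\alpha=\tau\theta+t\eta$ therefore satisfies
$$\alpha\wedge d\alpha=(\tau^2+\pi t^2|f|^2)\,\theta\wedge d\theta+t\,\eta\wedge d\tau\wedge\theta.\tag{13}$$

For $j=1,2,3$, let $D_j$ be the union of the open discs of radius $j\varrho$ about $\Sigma$. Choose $\varrho$ so that the largest discs are embedded and have disjoint closures. Let $\chi:\mathbb T\to[0,1]$ be smooth, supported in $D_1$, and equal to $1$ near $\Sigma$. Join the forms
$$\theta,\qquad\theta+\eta,\qquad\tau_0\theta+\eta,\qquad\tau_0\chi\theta+\eta$$
by three line segments. For a small constant $\tau_0>0$, all forms on this path are contact, by (13). Indeed, the first coefficient in (13) is always positive. The last term is $O(\tau_0)$ and occurs only over $\operatorname{supp}d\chi$, where $|f|$ is bounded below.

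Gray's theorem [Ge, Theorem 2.2.2] states that a smooth path of contact structures on a closed manifold is induced by an isotopy. It gives $\phi_1\in\mathcal D$ such that $\phi_1^*\theta$ is a function multiple of $\tau_0\chi\theta+\eta$. In particular,
$$\phi_1^*\theta(Z)=0\quad\text{outside }\mathrm{pr}^{-1}(D_1).\tag{14}$$
Set $C_0=4\sup\|D\phi_1^{-1}\|$.

**Step 2: nearly horizontal fibres inside the tubes.** We repeatedly wind the fibres into small spirals; compare the vertical curves of Antonelli and Young [AY].

Take $\gamma=\gamma_1$ from Lemma 1, and let $h$ be the primitive of $\omega(\gamma,\dot\gamma)-1$. For a smooth function $\varepsilon:M\to[0,\varepsilon_0]$ and a large integer $n$, put
$$\psi=R\big(\varepsilon n^{-1}\gamma\circ\delta_n,\ \varepsilon^2n^{-2}h\circ\delta_n\big).$$
We have $d(\gamma\circ\delta_n)=n^2(\dot\gamma\circ\delta_n)\theta+O(n)$, and likewise for $h$. Thus (3) gives
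$$\psi^*\theta=(1-\varepsilon^2)\theta+O(n^{-1}).\tag{15}$$

Also $\delta_n\psi\delta_n^{-1}=R(\tilde\varepsilon\gamma,\tilde\varepsilon^2h)$, where $\tilde\varepsilon=\varepsilon\circ\delta_n^{-1}$ has derivative $O(n^{-1})$. By (3), the differential of this map is within $C\varepsilon_0+O(n^{-1})$ of the identity, with $C$ depending only on $\gamma$ and $h$. Fix $\varepsilon_0\in(0,1)$ with $C\varepsilon_0<\frac12$. For large $n$, the map $\psi$ is then a local diffeomorphism. This remains true with $\varepsilon$ replaced by $t\varepsilon$, $0\le t\le1$, so $\psi\in\mathcal D$.

Choose a smooth $\chi_2:\mathbb T\to[0,1]$, supported in $D_2$ and equal to $1$ on $D_1$. Given $\phi\in\mathcal D$, use $\varepsilon=\varepsilon_0\,\chi_2\circ\mathrm{pr}\circ\phi^{-1}$. Then $\psi\phi=\phi$ outside $\mathrm{pr}^{-1}(D_2)$. By (15), replacing $\phi$ with $\psi\phi$ multiplies $\phi^*\theta(Z)$ by $1-\varepsilon_0^2\chi_2^2$, up to an arbitrarily small uniform error.

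Start from $\phi_1$ and repeat this $J$ times. By (14), the resulting function is arbitrarily close to $(1-\varepsilon_0^2)^J\phi_1^*\theta(Z)$. For large $J$ we obtain $\phi_2\in\mathcal D$ with
$$|\phi_2^*\theta(Z)|\le\beta,\qquad\phi_2=\phi_1\text{ outside }\mathrm{pr}^{-1}(D_2).$$

**Step 3: collapsing the uncontrolled region.** For every $\mu\in(0,1)$ there is a diffeomorphism $\varsigma$ of $\mathbb T$, isotopic to the identity, that scales each disc of $\overline{D_2}$ by $\mu$ and satisfies $\|D\varsigma\|\le4$. To construct it, take the identity outside $D_3$ and a radial map on each disc. Choose its profile to be $t\mapsto\mu t$ on $[0,2\varrho]$ and the identity near $3\varrho$, with derivative in $(0,4]$.

Choose $\mu$ with $\mu\sup\|D\phi_2^{-1}\|\le C_0$. Lift the isotopy using the connection $\theta$. This gives $\tilde\varsigma\in\mathcal D$ that covers $\varsigma$ and preserves $Z$.

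Put $\phi=\phi_2\tilde\varsigma^{-1}$. Then $|\phi^*\theta(Z)|\le\beta$, and
$$\mathrm{pr}\circ\phi^{-1}=\varsigma\circ\mathrm{pr}\circ\phi_2^{-1}.$$
Where $\mathrm{pr}\circ\phi_2^{-1}$ lies in $\overline{D_2}$, the differential has norm at most $C_0$ by the choice of $\mu$. Elsewhere $\phi_2^{-1}=\phi_1^{-1}$ locally, and the norm is at most $4\sup\|D\phi_1^{-1}\|=C_0$. ∎

**Proof of case (i).** Apply Lemma 5 with $\beta=1/(16C_0^2)$. For a large integer $\lambda$, put $F=\delta_\lambda\phi\delta_\lambda$, so that $\delta_\lambda^{-2}F\in\mathcal D$. Uniformly on $N$,
$$DF=\lambda^4\big(\Pi D\phi\,\Pi+O(\lambda^{-1})\big),$$
$$DF^{-1}=\lambda^{-2}\big((I-\Pi)D\phi^{-1}(I-\Pi)+O(\lambda^{-1})\big).$$
Since $(I-\Pi)D\phi^{-1}=D(\mathrm{pr}\circ\phi^{-1})$, for large $\lambda$ we have
$$\|DF\|\le2\beta\lambda^4,\qquad\|DF^{-1}\|\le2C_0\lambda^{-2}.$$
Thus $F$ is an $(a,b)$-map with $e^a=\lambda^2/(2C_0)$ and $e^b=\lambda^4/(8C_0^2)$. Hence $b=2a-\log2$, so $(a/b)^2>\frac14$. Proposition 2 completes the proofs of Theorems A and B. ∎
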